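\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\ep}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Unconditional well-posedness of KP-I]{On the sharp threshold for the unconditional well-posedness of the KP-I equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

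\begin{abstract}
We prove that the KP-I equation is unconditionally locally well-posed in $H^{s,0}(\R^2)$, $s\ge0$, if and only if $s>s_*$, where $s_*=0.04667\ldots$ is the real root of $8s^3-25s^2+44s-2$. At $s=s_*$ we construct a nonzero solution with zero initial datum.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the Cauchy problem for the KP-I equation
\begin{equation}\label{KP}
(u_t+u_{xxx}+uu_x)_x-u_{yy}=0,\qquad u(0)=\phi,
\end{equation}
where $u=u(t,x,y)$ is real valued and $(x,y)\in\R^2$. The equation describes weakly two-dimensional long water waves under strong surface tension. Its smooth solutions conserve
\[
\int_{\R^2}u^2\qquad\text{and}\qquad\int_{\R^2}\Bigl(\tfrac12u_x^2+\tfrac12(\partial_x^{-1}u_y)^2-\tfrac16u^3\Bigr).
\]
We work in the spaces $H^{s,0}$, with norm $\|\jb{\xi}^s\hat\phi(\xi,\eta)\|_{L^2}$. For $s\ge0$ the equation makes sense in distributions for every $u\in L^\infty_TH^{s,0}$. Following Kato \cite{Kato}, well-posedness is called unconditional if uniqueness holds in this whole class.

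Molinet, Saut and Tzvetkov \cite{MST} showed that \eqref{KP} cannot be solved by Picard iteration in Sobolev spaces. Ionescu, Kenig and Tataru \cite{IKT} obtained global well-posedness in the energy space with short time Bourgain spaces. Their method gives local well-posedness in $H^{s,0}$ for $s\ge1$ \cite{GPW}, and for $s>1/2$ by the independent works of Guo \cite{Guo} and of Kinoshita, Sanwal and Schippa \cite{KSS}. In these results uniqueness is conditional. Guo and Molinet \cite{GM} proved unconditional local well-posedness for $s>3/4$, and unconditional global well-posedness in the energy space. In the negative direction, Radu \cite{Radu} constructed non unique singular solutions below $L^2$, for which the nonlinearity is defined through the Fourier transform (see also \cite{Christ}).

For the KdV equation, and for some equations with weaker dispersion, unconditional uniqueness holds in $L^2$ \cite{Zhou,MZ}. One may thus expect the threshold for \eqref{KP} to be $s=0$. We show that it is positive, and we compute it. Set
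\begin{equation}\label{sstar}
s_*=\max_{0\le\kappa\le1}\frac{\kappa(1-2\kappa-\kappa^2)}{2(1+\kappa)}=0.04667\ldots
\end{equation}
The maximum is attained at the real root $\kappa_*=0.19743\ldots$ of $2\kappa^3+5\kappa^2+4\kappa-1$, and $s_*$ is the real root of $8s^3-25s^2+44s-2$.

\begin{theorem}\label{main}\text{ }\\
(1) Let $s>s_*$. For every $\phi\in H^{s,0}(\R^2)$ there are $T=T(\|\phi\|_{H^{s,0}})>0$ and a solution $u\in C([0,T];H^{s,0})$ of \eqref{KP}. It is the only solution in $L^\infty(0,T;H^{s,0})$, and it depends continuously on $\phi$.\\
(2) There are $T>0$ and a solution $u\in C([0,T];H^{s_*,0})$ of \eqref{KP} with $\phi=0$ that does not vanish identically on any interval $[0,T']$, $T'>0$. In particular, unconditional uniqueness fails for $0\le s\le s_*$.
\end{theorem}

The proof of (1) has two steps. In Sections \ref{S3} and \ref{S4} we show that any solution in $L^\infty_TH^{s,0}$, $s>s_*$, has some Bourgain type regularity. The danger is that high$\times$high interactions feed each frequency from much higher ones. To rule this out we use the classical parametrization $(\xi,\eta)=(p-q,p^2-q^2)$ coming from the Lax pair. A forcing term in $L^1$ cannot concentrate the wave it creates in a thin strip $\{p\in J\}$. On the other hand, a resonant high$\times$high interaction is efficient only for waves that are so concentrated. Playing these two facts against each other improves the regularity as long as $s>s_*$.

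In Sections \ref{S5} and \ref{S6} we derive energy estimates. As in \cite{MV}, we combine $L^\infty_tL^2$ and Bourgain norms, and we rely on the trilinear estimate of \cite{IKT}. As in \cite{IKT,GM}, differences are measured in a weaker norm with a low frequency weight. We gain half a derivative over \cite{Guo,KSS} thanks to an interaction Morawetz identity in the variable $y$, in the spirit of \cite{PV,IT}.

Part (2) is proved in Section \ref{S7} by convex integration \cite{DS}, with intermittent building blocks \cite{BV}. As in the work of Bru\`e, Colombo and Kumar \cite{BCK} on the Euler equations, the blocks move and cancel the error only after averaging in time. Here they are wave packets in resonance with the error, and they emit a radiation that has to be solved for exactly.

\begin{remark}
The formula \eqref{sstar} can be read as follows. An error at frequency $N$, of size $N^{-\rho}$ in $L^1$ and with an envelope varying on boxes $N^{-\kappa}\times N^{-1-\kappa}$, is cancelled by packets of frequency $N^b$ and of $L^2$ norm $N^{-\rho/2}$. The error of these packets has the same form when $b=\frac{1+\kappa}{2\kappa}$ and $\rho=\frac12(1-2\kappa-\kappa^2)$. The packets are bounded in $H^{s,0}$ when $s\le\rho/(2b)$.
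\end{remark}

\begin{remark}
For finite energy data, (1) shows that the global solution of \cite{IKT,GM} is the only one in $L^\infty_{loc}(\R;H^{s,0})$, $s>s_*$. The KP-II equation, which is also covered by the local result of \cite{GM}, is not considered here.
\end{remark}

\section{Preliminary}\label{S2}

After dilating $t$, $y$ and $u$, the equation reads
\begin{equation}\label{eq}
\cL u+\partial_x(u^2)=0,\qquad\cL=\partial_t+\tfrac14\partial_x^3-\tfrac34\partial_x^{-1}\partial_y^2 .
\end{equation}
For $\zeta=(\xi,\eta)$ with $\xi\ne0$ we set
\[
k=\eta/\xi,\qquad p=\tfrac12(k+\xi),\qquad q=\tfrac12(k-\xi),\qquad\omega=\tfrac14\xi^3+\tfrac34\eta^2/\xi=p^3-q^3,
\]
and $U(t)=e^{it\omega(D)}$. The map $\zeta\mapsto-\zeta$ exchanges $p$ and $q$. If $\zeta=\zeta_1+\zeta_2$, a direct computation gives
\begin{gather}
\Omega:=\omega(\zeta)-\omega(\zeta_1)-\omega(\zeta_2)=\frac{3\xi_1\xi_2}{4\xi}\bigl(\xi^2-(k_1-k_2)^2\bigr)=\frac{3\xi_1\xi_2}{\xi}(p_1-q_2)(p_2-q_1),\label{res}\\
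p-p_1=\frac{\xi_2}{\xi}(p_2-q_1),\qquad q-q_2=-\frac{\xi_1}{\xi}(p_2-q_1).\label{match}
\end{gather}
The equation is invariant under the Galilean shifts $k\mapsto k+c$. It is also invariant under $u\mapsto\lambda^2u(\lambda^3t,\lambda x,\lambda^2y)$, which for $\lambda\le1$ multiplies the $H^{s,0}$ norm by at most $\lambda^{1/2}$.

We denote by $P_N$, $N\in2^\Z$, the smooth projection on $|\xi|\sim N$, and we write $v_N=P_Nv$. We denote by $Q_L$, $L\ge1$ dyadic, the smooth projection on $\jb{\tau-\omega}\sim L$. ``Frequency'' refers to $|\xi|$, and ``modulation'' to $\jb{\tau-\omega}$. Functions defined on $[0,T]$, $T\le1$, are extended by zero. We set
\[
\|v\|_\cE=\|v\|_{L^\infty_tL^2_{xy}},\qquad\|v\|_X=\sup_LL^{1/2}\|Q_Lv\|_{L^2_{txy}} .
\]
Up to Section \ref{S6}, $A\lea B$ means $A\le C_\epsilon N^\epsilon B$ for all $\epsilon>0$, where $N\ge1$ is the largest frequency involved.

The kernel of $P_NU(t)$ satisfies (see \cite{Saut} and \cite[Section 2]{GM})
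\begin{equation}\label{disp}
\|P_NU(t)\delta\|_{L^\infty}\les\min(N^{3/2}|t|^{-1/2},|t|^{-1}).
\end{equation}
By the $TT^*$ method, for $N\ge1$,
\begin{equation}\label{Str}
\|Q_LP_{\le N}v\|_{L^2_tL^\infty_{xy}}\lea L^{1/2}\min(1,N^3/L)^{1/4}\|v\|_{L^2},\qquad\|P_{\le N}v\|_{L^2_tL^\infty_{xy}}\lea\|v\|_X .
\end{equation}
Taking the Fourier transform, a solution $u\in L^\infty_TL^2$ satisfies the Duhamel formula. Hence it is weakly continuous, and $P_{\le N}u\in C([0,T];L^2)$. If $\cL v=F$ on $(0,T)$, then, counting the jumps at $0$ and $T$,
\begin{equation}\label{lin}
L^{1/2}\|Q_Lv\|_{L^2}\les\|v\|_\cE+L^{-1/2}\|Q_LF\|_{L^2}.
\end{equation}
The norm $X$ is the $B^{1/2}_{2,\infty}(\R;L^2)$ norm of $U(-t)v(t)$. Its characterization by differences gives $\|1_{[0,t]}v\|_X\les\|v\|_X+\|v\|_\cE$.

Let $\Lambda_m(v_1,v_2,v_3)$ be the form $\int v_1v_2v_3\,dtdxdy$ with a symbol $m(\zeta_1,\zeta_2,\zeta_3)$ inserted.

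\begin{lemma}\label{tri}
Let $v_i$ have frequency $\sim N_i$ and modulation $\les L_i$, and let $|m|\le1$. Then
\begin{equation}\label{T}
|\Lambda_m(v_1,v_2,v_3)|\les\Gamma\,(L_1L_2L_3)^{1/2}\prod_i\|v_i\|_{L^2},\qquad\Gamma=(N_1N_2N_3+L_{\max})^{-1/2}.
\end{equation}
If $N_1\ll N_2$, one may also take $\Gamma=(N_1/N_2)^{1/2}\max(L_2,L_3)^{-1/2}$. For $1\le L_0\le L_{\min}$, one of the norms $\|v_i\|_{L^2}$ may be replaced by $\sup_{|I|=1/L_0}\|v_i\|_{L^2(I\times\R^2)}$.
\end{lemma}

\begin{proof}
The bound \eqref{T} is the smoothing estimate of \cite[Section 5]{IKT} combined with the $L^4$ Strichartz estimate. It is stated in this form, for nonnegative Fourier transforms, in \cite[Lemma 2.2(a)]{Guo}.

For the second value of $\Gamma$, fix $\zeta$ with $|\xi|\sim N_2$ and write $\Omega=\frac34\xi_1\xi_2\xi-\frac{3\xi}{4\xi_1\xi_2}(\eta_1-k\xi_1)^2$. Uniformly in $\lambda$,
\[
\int_{|\xi_1|\sim N_1}\delta(\Omega-\lambda)\,d\zeta_1\les N_1^{1/2}\int_{|\xi_1|\sim N_1}|\tfrac34\xi_1\xi_2\xi-\lambda|^{-1/2}d\xi_1\les N_1/N_2 .
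\]
By Cauchy--Schwarz, $\|v_1v_i\|_{L^2}\les(N_1L_1L_i/N_2)^{1/2}\|v_1\|_{L^2}\|v_i\|_{L^2}$ for $i=2,3$, and the same holds for the moduli of the Fourier transforms.

For the last claim, insert $\sum_j\chi(L_0t-j)^3=1$, with $\hat\chi\in C_0^\infty$, and use Cauchy--Schwarz in $j$.
\end{proof}

We take $L_0=L_{\min}$, bound the factor of lowest modulation in $\cE$, and sum over the modulations. For $v_i$ of frequency $\sim N_i$ this yields
\begin{equation}\label{T2}
\Bigl|\int v_1v_2v_3\Bigr|\les\frac{\log^3(2+N_1N_2N_3)}{\jb{N_1N_2N_3}^{1/2}}\sum_{\rm cyc}\|v_1\|_X\|v_2\|_X\|v_3\|_\cE .
\end{equation}

\section{Refined bilinear estimates}\label{S3}

Let $\Pi_J$ and $\Pi'_J$ be the Fourier projections on $\{p\in J\}$ and $\{q\in J\}$. For real $v$ we have $\|\Pi_Jv\|_{L^2_{xy}}=\|\Pi'_Jv\|_{L^2_{xy}}$. We set
\[
\|v\|_{\delta,r}=\bigl\|\,\|\Pi_{[i\delta,(i+1)\delta)}v(t)\|_{L^2_{xy}}\bigr\|_{L^2_t\ell^r_i},\qquad\delta_{N,L}=(L/N)^{1/2},
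\]
\[
[v]_{N,L}=\|v\|_{L^2}+\sup_{\delta\ge L^{3/4}N^{-5/4}}(\delta_{N,L}/\delta)^{1/2}\|v\|_{\delta,\infty}.
\]
Note that $\|v\|_{\delta,4}^2\le\|v\|_{L^2}\|v\|_{\delta,\infty}\le\|v\|^2_{L^2}$. Below, $c_0$ is a small absolute constant.

\begin{lemma}\label{kernel}
Fix $\chi\in C_0^\infty(\R)$ and $\psi\in C^\infty_0(\R\setminus\{0\})$. Let $\Theta>0$ and $0<\delta_2\le\delta_1\le c_0$, with $\delta_2=\delta_1$ or $\delta_2\ge\Theta^{-3/4}$. With $\Phi(p)=xp+yp^2+tp^3$, set
\[
K_i(t,x,y)=\iint e^{i\Phi(p)-i\Phi(q)}\chi\Bigl(\frac p{\delta_1}-i\Bigr)\chi\Bigl(\frac{q-q_0}{\delta_2}\Bigr)\psi(p-q)\,dp\,dq .
\]
Then $(\sum_{i\in\Z}|K_i|^2)^{1/2}\le\bar K(|t|)$, where $\bar K$ is nonincreasing and
\[
\int_0^\Theta\bar K\les\log(2+\Theta)\min(1,\delta_2\Theta^{1/2}).
\]
\end{lemma}

\begin{proof}
By a partition of unity we may insert a cutoff $\Xi(p)$ to an interval $I$ of length $c_0$, at distance $\sim1$ from the interval $J$ to which $q$ is confined. Writing $\psi$ as a Fourier integral only translates $x$. It thus suffices to bound $S|E|$, where
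\[
E=\int\chi\Bigl(\frac{q-q_0}{\delta_2}\Bigr)e^{i\Phi}dq,\qquad E_i=\int\chi\Bigl(\frac p{\delta_1}-i\Bigr)\Xi\,e^{i\Phi}dp,\qquad S^2=\sum_i|E_i|^2 .
\]
By Poisson's formula, $\sum_ne^{2\pi inh}\chi(p/\delta_1-n)$ is a sum of characters in $p$ whose coefficients are bounded in $\ell^1$, uniformly in $h\in[0,1]$. Parseval's identity in $h$ then gives $S\les\sup_\lambda|\int\Xi e^{i\Phi+i\lambda p}dp|$. By van der Corput's lemma, $S\les\min(\delta_1^{1/2},|t|^{-1/3})$.

If $|\Phi''|\ge c_0|t|$ on $I\cup J$, van der Corput's lemma also gives
\[
S|E|\les\jb t^{-1/2}\min(\delta_2,|t|^{-1/2}).
\]
Otherwise the vertex of the parabola $\Phi'$ is $O(c_0)$-close to $I$ or to $J$. Then $|\Phi''|\les|t|$ on both intervals, and $|\Phi'|\gtrsim|t|$ on at least one of them. Integrating by parts on that interval, we get
\[
S|E|\les\delta_2\jb{\delta_2t}^{-2}\min(\delta_1^{1/2},|t|^{-1/3})\qquad\text{or}\qquad S|E|\les\delta_2\delta_1^{1/2}\jb{\delta_1t}^{-2}.
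\]
Let $\bar K$ be a multiple of the sum of these three bounds. The first has an acceptable integral. The integral of the third is $\les\delta_2\delta_1^{1/2}\min(\delta_1^{-1},\Theta)\le\min(1,\delta_2\Theta^{1/2})$. This also covers the second when $\delta_2=\delta_1$. When $\delta_2\ge\Theta^{-3/4}$, the integral of the second is $\les\delta_2^{1/3}\le\min(1,\delta_2\Theta^{1/2})$.
\end{proof}

\begin{proposition}\label{bil}
Let $N,L\ge1$.\\
(a) We have $[Q_LP_Nf]_{N,L}\lea L^{1/2}\|f\|_{L^2_tL^1_{xy}}$.\\
(b) Let $M\gg N$, $L'\ge L$ and $\delta'=L'/(NM)$. Let $v_1,v_2$ be real, with frequency $\sim M$ and modulation $\les L'$. Then
\[
[Q_LP_N(v_1v_2)]_{N,L}\lea L^{1/2}\|v_2\|_\cE\min\bigl\{(\delta'/\delta_{N,L})^{1/2}\|v_1\|_{L^2},\ \|v_1\|_{\delta',4}\bigr\},
\]
where $\|v_1\|_{\delta',4}$ is replaced by $\|v_1\|_{L^2}$ if $\delta'\ge c_0N$.
\end{proposition}

\begin{proof}
Rescale to $N=1$. Then $L=1/\Theta$, where $\Theta$ is the former $N^3/L$. Moreover $\delta_{N,L}=\Theta^{-1/2}$, and the admissible widths are $\delta\ge\Theta^{-3/4}$. Widths $\delta\ge c_0$ are controlled by the $L^2$ norm, since $\delta_{N,L}\les\delta$ for all admissible $\delta\ge c_0$. We have $Q_Lf(t)=\int\varrho(t-t')U(t-t')f(t')dt'$ with $|\varrho(t)|\les L\jb{Lt}^{-2}$. Since $\bar K$ is monotone,
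\begin{equation}\label{schur}
\sup_{t,t'}\int|\varrho(t-t'')|\bar K(|t'-t''|)\,dt''\les L\int_0^\Theta\bar K .
\end{equation}

(a) The $L^2$ bound is dual to \eqref{Str}. For a strip $J$ of width $\delta$, we expand $\|\Pi'_JQ_LP_1f(t)\|_{L^2}^2$ after majorizing the projection by a smooth multiplier. The resulting kernel is a sum of $O(1)$ kernels $K_i$ with $\delta_1=c_0$ and $\delta_2=\delta$. By \eqref{schur} and Schur's test,
\[
\|\Pi'_JQ_LP_1f(t)\|^2_{L^2}\lea L\,\delta\,\Theta^{1/2}\int|\varrho(t-t')|\,\|f(t')\|_{L^1}^2dt',
\]
uniformly in $J$. The same holds for $\Pi_J$, and (a) follows.

(b) If $\delta'\ge c_0$, we use (a) when $\Theta\ge1$ and \eqref{Str} when $\Theta<1$. Let then $\delta'<c_0$, and let $F=Q_LP_1(v_1v_2)$. Let $I_i=[i\delta',(i+1)\delta')$, and let $J$ have length $\delta_2\le\delta'$.

In the product we have $|\Omega|\les L'$. Since $(p_1-q_2)+(p_2-q_1)=\xi$, \eqref{res} shows that one of these two numbers is $O(L'/M^2)$. By \eqref{match}, $(p,q)$ is then within $O(\delta')$ of $(p_1,q_2)$ or of $(p_2,q_1)$. Let $\tilde I_i$ and $\tilde J$ be the corresponding $O(\delta')$-neighborhoods of $I_i$ and $J$. As $|p_1-q_1|\sim M\gg1$, the two alternatives are disjoint, and
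\[
\Pi_{I_i}\Pi'_JF=\Pi_{I_i}\Pi'_JQ_LP_1\bigl(\Pi_{\tilde I_i}v_1\,\Pi'_{\tilde J}v_2+\Pi_{\tilde I_i}v_2\,\Pi'_{\tilde J}v_1\bigr).
\]

Both products have the form $a_ib$. Let primes denote evaluation at times $t'$ and $t''$. By Cauchy--Schwarz, first in space and then in $i$,
\begin{align*}
\sum_i|\langle K_i(t''-t')*(a_i'b'),a_i''b''\rangle|&\le\sum_i\|a_i'\|_{L^2}\|a_i''\|_{L^2}\Bigl(\iint|K_i|^2|b'|^2|b''|^2\Bigr)^{1/2}\\
&\le\bar K(|t'-t''|)\,\|a_i'\|_{\ell^4L^2}\|a_i''\|_{\ell^4L^2}\|b'\|_{L^2}\|b''\|_{L^2}.
\end{align*}
We may also replace $\ell^4$ by $\ell^2$ and $\bar K$ by the trivial bound $C\delta'\delta_2$ for $|K_i|$. Set $r_1=\delta'\Theta^{1/2}$ and $r_2=\delta_2\Theta^{1/2}$. Arguing as in (a), we obtain
\begin{equation}\label{core}
\sum_i\|\Pi_{I_i}\Pi_J'Q_LP_1(a_ib)(t)\|_{L^2}^2\lea L\,C_r\int|\varrho(t-t')|\,\|a_i(t')\|_{\ell^rL^2}^2\|b(t')\|_{L^2}^2\,dt'
\end{equation}
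for $r=4$ and $r=2$, with $C_4=\min(1,r_2)$ and $C_2=r_1r_2$.

Take first $\delta_2=\delta'$ and sum over the intervals $J$ of a partition. For the second product we exchange the roles of $p$ and $q$, so that $v_1$ always plays the role of $a_i$. We get
\[
\|F\|_{L^2}\lea L^{1/2}\|v_2\|_\cE\min\bigl\{\min(1,r_1)^{1/2}\|v_1\|_{\delta',4},\ r_1\|v_1\|_{L^2}\bigr\}.
\]
This is the required bound for $\|F\|_{L^2}$. It also handles all widths $\delta\ge\delta'$, since then $\delta_{N,L}/\delta\le1/r_1$.

For $\delta<\delta'$ we take $\delta_2=\delta$ in \eqref{core}. For both products,
\[
\|a_i\|_{\ell^rL^2}\|b\|_{L^2}\les\|\Pi_{I_i}v_1\|_{\ell^rL^2}\|v_2\|_{L^2},
\]
and the right-hand side does not depend on $J$. This completes the proof.
\end{proof}

\section{Regularity of weak solutions}\label{S4}

In this section $s_*<s<0.047$, and $u\in L^\infty_TH^{s,0}$ solves \eqref{eq} with $T\le1$.

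\begin{proposition}\label{reg}
If $\|u\|_{L^\infty_TH^{s,0}}\le\ep\le1$, then $\|u_{\le1}\|_X\les\ep$ and $\|u_N\|_X\les\ep N^{\frac12-\frac s4}$ for $N\ge1$.
\end{proposition}

Dividing $u$ by $\ep$ only puts a factor $\ep\le1$ in front of the nonlinearity, so we may assume $\ep=1$. Since $\|P_N(u^2)\|_{L^\infty_tL^1}\les N^{-s}$, \eqref{lin} and \eqref{Str} give
\begin{equation}\label{triv}
\|u_{\le1}\|_X\les1,\qquad\|u_N\|_X\lea N^{1-s}.
\end{equation}
We can apply the same argument to $1_Iu$. As $Q_L$ acts on the time scale $1/L$, it follows that
\begin{equation}\label{loc}
\|Q_Lu_N\|_{L^2(I\times\R^2)}\lea N^{-s}L^{-1/2}(1+N|I|^{1/2})\qquad\text{if }|I|\ge1/L .
\end{equation}

For $L\ge2$ we single out the high$\times$high interactions in which an input has modulation larger than $L$:
\[
h_{N,L}=-\cL^{-1}Q_LP_N\partial_x\sum_{M\sim M'\gg N}\ \sum_{L'>L}\bigl(Q_{L'}u_M\,Q_{\le L'}u_{M'}+Q_{<L'}u_M\,Q_{L'}u_{M'}\bigr).
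\]

\begin{lemma}\label{rest}
Let $1\le\vartheta\le2.1$ and $\theta=(1+\vartheta)/2$. If $\|u_N\|_X\lea N^{\vartheta/2-s}$ for all $N\ge1$, then
\[
L^{1/2}\|Q_Lu_N-h_{N,L}\|_{L^2}\lea N^{\theta/2-s}\qquad\text{for }L\ge\max(2,N^\theta).
\]
\end{lemma}

\begin{proof}
By \eqref{lin} and duality, we have to bound $NL^{-1/2}|\int\varphi f|$. Here $\varphi$ has frequency $\sim N$, modulation $\sim L$ and norm $1$ in $L^2$, and $f$ is the remaining part of $u^2$. The sums over modulations below cost only powers of $\log N$, or of $\log M$, because $\Gamma$ decays in $L_{\max}$.

The high$\times$high terms with both modulations $\le L$ contribute, by Lemma \ref{tri} and \eqref{triv},
\[
\sum_{M\gg N}N^{1/2}M^{-1}M^{1-s+}M^{-s}\lea N^{1/2-2s}.
\]

The other terms are $u_{N'}u_{N''}$ with $N'\les N''\sim N$. Let $K=N^{\theta-1}$. We have $\|u_{\le K}\|_{L^2_tL^\infty}\lea K$, so the frequencies $N'\le K$ contribute $NL^{-1/2}KN^{-s}\le N^{\theta/2-s}$.

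For $N'>K$ we use Lemma \ref{tri}. If $u_{N''}$ has the lowest modulation, we bound it in $\cE$ and get $N'^{-1/2}\|u_{N'}\|_XN^{-s}\lea N^{1/2-s}$. If $u_{N'}$ has the lowest modulation, we bound it in $\cE$. If $\varphi$ has, we take $L_0=L$ and apply \eqref{loc} to $u_{N'}$. In these two cases we get
\[
N'^{-1/2}(1+N'L^{-1/2})\|u_{N''}\|_X\lea N^{\frac{1-\theta}2}N^{\theta-\frac12-s}=N^{\theta/2-s}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{reg}]
For $0\le\kappa<1$ we define
\[
\lambda=\min\Bigl(\frac{4\kappa}{1+\kappa},1-\kappa\Bigr),\quad c=\frac12+\frac\kappa4,\quad\vartheta=\frac1c\Bigl(1+s-\frac{\kappa+\lambda}4\Bigr),\quad\theta=\frac{1+\vartheta}2,\quad R=\frac\kappa2+\frac\lambda4 .
\]
Then $c(\vartheta-1)=\frac12+s-R>0$, and $\vartheta$ decreases from $2+2s$ to $1+4s/3$. We say that $H(\kappa)$ holds if, for all $N,L\ge1$, we can write $Q_Lu_N=g+h$ with $g,h$ real, of frequency $\sim N$ and modulation $\les L$, and
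\[
\|g\|_{L^2}\lea N^{-s}\min(1,N^\theta/L)^{1/2},\qquad[h]_{N,L}\lea N^{-s}(N^\vartheta/L)^c=N^{1-\frac{\kappa+\lambda}4}L^{-\frac12-\frac\kappa4}.
\]
For $L\les N^\theta$ one can take $h=0$. The property $H(\kappa)$ implies $\|h\|_{L^2}\lea N^{-s}$ and $\|u_N\|_X\lea N^{\vartheta/2-s}$. It thus suffices to prove $H(\kappa)$ for $\kappa$ close to $1$.

The property $H(0)$ follows from Proposition \ref{bil}(a), with $g$ the contribution of the jumps. We show that $H(\kappa)$ implies $H(\tilde\kappa)$ for $\tilde\kappa>\kappa$ close to $\kappa$, with a step that is uniform on compact subsets of $[0,1)$. Tildes refer to $\tilde\kappa$. The main point is the bound
\begin{equation}\label{goal}
[h_{N,L}]_{N,L}\lea NL^{-1/2}\cdot N^{-\frac{\tilde\kappa+\tilde\lambda}4}L^{-\frac{\tilde\kappa}4}\qquad\text{for }L\ge N^{\tilde\theta}.
\end{equation}
Indeed, \eqref{goal} and Lemma \ref{rest} give $\|u_N\|_X\lea N^{\tilde\vartheta/2-s}$, since $\theta<\tilde\vartheta$. A second application of Lemma \ref{rest} then gives $H(\tilde\kappa)$.

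To prove \eqref{goal}, we write $Q_{L'}u_M=g+h$ in the definition of $h_{N,L}$ and apply Proposition \ref{bil}(b). The other factor is bounded by $M^{-s}$ in $\cE$. We drop the common factor $NL^{-1/2}$ and set
\[
\mathsf X=\frac{\delta'}{\delta_{N,L}}=\frac{L'}{M(NL)^{1/2}},\qquad\mathsf G=\frac{\delta'}{\delta_{M,L'}}=\frac{(L'/M)^{1/2}}N,\qquad\mathsf A=\Bigl(\frac{M^\vartheta}{L'}\Bigr)^c,\qquad\mathsf A_-=\min(1,\mathsf A).
\]

\medskip\noindent$\bullet$ \emph{Contribution of $g$.} Each term is $\lea M^{-2s}\min(1,\mathsf X)^{1/2}\min(1,M^\theta/L')^{1/2}$. For $0\le\sigma<1$, the sum over $L'$ is $\lea M^{-2s+\sigma(\theta-1)/2}(NL)^{-\sigma/4}$. We take $\sigma=2\tilde R$. As $L\ge N$, the last factor is acceptable. The sum over $M$ converges because
\[
2R(\theta-1)\le2R(\tfrac12+s-R)\le\tfrac12(\tfrac12+s)^2<4s .
\]

\medskip\noindent$\bullet$ \emph{Contribution of $h$ when $L'M\ge N^4$.} In this region the width $\delta'$ is admissible in $[h]_{M,L'}$. Each term is thus $\lea M^{-2s}$ times any of
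\begin{equation}\label{three}
\mathsf X^{1/2}\mathsf A_-,\qquad\mathsf A_-,\qquad(\mathsf A_-\mathsf A)^{1/2}\mathsf G^{1/4}.
\end{equation}
(When $\delta'\ge c_0N$ we have $\mathsf G\gtrsim1$, and the third bound follows from the second.) We take the geometric mean with weights $\kappa$, $1-\kappa-\lambda$ and $\lambda$. This gives $M^{-2s}\mathsf X^{\kappa/2}\mathsf G^{\lambda/4}\mathsf A^v$ for any $v\in[\lambda/2,1]$. The choice $vc=\kappa/2+\lambda/8$ satisfies $\lambda/2\le v<1$, and it yields
\[
M^{-2s+v(\frac12+s-R)}\,N^{-\frac{\kappa+\lambda}4}L^{-\frac\kappa4}.
\]
We claim that the exponent of $M$ is negative. If $\lambda=4\kappa/(1+\kappa)$, then $v=2\kappa/(1+\kappa)$, and the claim is equivalent to
\[
s>\frac{\kappa(1-2\kappa-\kappa^2)}{2(1+\kappa)},
\]
which holds by \eqref{sstar}. If $\lambda=1-\kappa$, the claim is equivalent to $3\kappa^2-(2-4s)\kappa+28s-1>0$. This polynomial has negative discriminant for $0.046\le s\le0.047$.

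We now use instead the weights given by $\tilde\kappa,\tilde\lambda$, with $vc$ slightly larger than $\tilde\kappa/2+\tilde\lambda/8$. By continuity the exponent of $M$ remains negative, and the exponent of $L'$ becomes negative. The sum is therefore acceptable.

\medskip\noindent$\bullet$ \emph{Contribution of $h$ when $L'M<N^4$.} There are $O(\log^2N)$ such terms. Let $\tau=\theta-1$ and $\mu=\max\bigl(0,\frac{\tau-2s}{2+2\tau}\bigr)$. By the first bound in \eqref{three}, with $vc=\frac12-\mu$, each term is
\[
\lea M^{-2s}\mathsf X^{1/2}\mathsf A^v\le(ML')^\mu(NL)^{-1/4}\le N^{4\mu}(NL)^{-1/4}.
\]
By continuity, this is acceptable for $L\ge N^{\tilde\theta}$ provided that
\[
16\mu<1-\kappa-\lambda+(1-\kappa)\theta=(5+\kappa)\tau-4s .
\]
This is clear if $\mu=0$. Otherwise it follows from $5\tau^2-(3+4s)\tau+12s>0$, which holds because $(3+4s)^2<240s$. This proves \eqref{goal}.
\end{proof}

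\section{A priori estimates on the solutions}\label{S5}

We fix $s_0\in(s_*,0.047)$. For $\gamma$ between $\gamma_0=\frac14+\frac14s_0$ and $\gamma_1=\frac12+\frac34s_0$, we set $\nu=2\gamma-\frac12-\frac78s_0$ and
\[
\|v\|_{Z_M}=\|v\|_\cE+\jb M^{-\gamma}\|v\|_X,\qquad\|v\|_{Z^\sigma}=\|v_{\le1}\|_{Z_1}+\sup_{M\ge1}M^\sigma\|v_M\|_{Z_M}.
\]
Note that $\nu\le\gamma-s_0/8$, and that $\nu=-3s_0/8$ when $\gamma=\gamma_0$.

We treat solutions and their differences at once. Let $z,w\in L^\infty_TL^2$ be real, with $\|z\|_{Z^{s_0}}\le\ep\le1$. We assume that, for all $M\in2^\Z$,
\begin{equation}\label{para}
\begin{gathered}
\cL w_M+\partial_xP_M(z_{\ll M}w)=F_M\in L^2_TL^1_{xy},\qquad\|w_M\|_{Z_M}\le\beta_M\sim\beta_{2M},\\
\Bigl|\int gF_M\Bigr|\les\ep\beta_M\jb M^\nu\|g\|_{Z_M}\quad\text{for all $g$ of frequency }\sim M.
\end{gathered}
\end{equation}
By \eqref{Str} we have $w_M\in L^2_TL^\infty$, so the energy identities below are justified by truncating in $\eta$. We write $\tilde w$ for the part of $w$ of frequency $\sim M$.

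\begin{lemma}\label{comm}
Let $M\gg1$. Let $m(k)$ be real with $|m|+M|m'|\les1$, let $f=m(D)w_M$, and let $a=a(t,y)$ be bounded. Then $|\int af\,\cL f|\les\ep\beta_MM^\nu\|af\|_{Z_M}$.
\end{lemma}

\begin{proof}
The term $F_M$ is handled by \eqref{para}. For $N\ll M$ we write
\[
m(D)\partial_xP_M(z_N\tilde w)=z_N\partial_xf+[m(D)\partial_xP_M,z_N]\tilde w,
\]
and we note that $\int af\,z_N\partial_xf=-\frac12\int af\,f\,\partial_xz_N$. We obtain a form $\Lambda_{\mathsf m}(z_N,\tilde w,af)$ with $|\mathsf m|\les\min(M,N+|k-k_2|)$, in the notation of \eqref{res}. We have $|k-k_2|\sim\frac NM|k_1-k_2|$, and $|k_1-k_2|^2\les M^2+|\Omega|/N$ by \eqref{res}. Hence, on each modulation piece,
\[
|\mathsf m|\,(NM^2+L_{\max})^{-1/2}\les\min(N^{1/2}M^{-1},ML_{\max}^{-1/2}).
\]
As in \eqref{T2}, the form is then bounded by
\[
N^{1/2}M^{-1}\log^3(M^4/N)\,M^{2\gamma}\jb N^{-s_0}\ep\beta_M\|af\|_{Z_M},
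\]
and we sum over $N\ll M$.
\end{proof}

The next lemma is a bilinear estimate between $w_M$ and a free low frequency wave, on the whole interval $[0,T]$. We set $\rho_f(t,y)=\int f^2dx$.

\begin{lemma}\label{mor}
Let $M\gg1$, $N\le M^{1/2}$, and $M/8\le|k_0-k_1|\les M$. Let $V$ be a real free wave with $\|V\|_\cE\le1$ and spectrum in $\{|\xi|\le2N,\ |k-k_1|\le c_0M\}$. Let $f=m_0\bigl(\frac{k(D)-k_0}{c_0M}\bigr)w_M$, where $m_0$ is real, is supported in $[-1,1]$, and satisfies $\|m_0\|_\infty+\|m_0'\|_\infty\le1$. Then
\[
\iint\rho_V\rho_f\,dydt\lea M^{-1}(1+M^\nu)\beta_M^2 .
\]
\end{lemma}

\begin{proof}
By Galilean invariance we may take $k_1=0$. Let $\cB<\infty$ be the supremum of the left-hand side over all $V$ and $m_0$ as above. With $j_f=\int f\,k(D)f\,dx$ we have $\partial_t\rho_f=\frac32\partial_yj_f+2\int f\cL f\,dx$. Setting $a=\int_{-\infty}^y\rho_V\in[0,1]$, we get
\[
\frac d{dt}\int a\rho_f\,dy=\frac32\int(j_V\rho_f-\rho_Vj_f)\,dy+2\iint af\cL f\,dxdy .
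\]
The functions $k(D)V/(c_0M)$ and $(k(D)-k_0)f/(2c_0M)$ are of the same type as $V$ and $f$. Therefore $\iint(\rho_Vj_f-j_V\rho_f)$ differs from $k_0\iint\rho_V\rho_f$ by at most $3c_0M\cB$. Taking the supremum and using Lemma \ref{comm},
\begin{equation}\label{MB}
M\cB\les\beta_M^2+\beta_MM^\nu\bigl(\beta_M+M^{-\gamma}\sup\|af\|_X\bigr).
\end{equation}

The space-time spectrum of $a$ lies in $\{|\tau|\le M|\eta|,\ |\eta|\les NM\}$. We decompose $a$ into $O(\log M)$ bounded pieces $a_\mu$ with $|\eta|\sim\mu$, the lowest one containing all $|\eta|\les1/M$. Multiplication by $a_\mu$ changes the modulation of $f$ by $O(M\mu)$. Thus $L^{1/2}\|Q_L(a_\mu f)\|_{L^2}\les\|f\|_X$ if $L\gg M\mu$, and for all $L$ if $a_\mu$ is the lowest piece.

For the other pieces, $|a_\mu|^2\les|a_\mu|$, and $\mu|a_\mu|$ is bounded by an average of $y$-translates of $\rho_V$. So $\|a_\mu f\|_{L^2}^2\les\cB/\mu$, which handles $L\les M\mu$. We conclude that $\|af\|_X\lea M^\gamma\beta_M+(M\cB)^{1/2}$. Since $\nu<\gamma$, the lemma follows from \eqref{MB}.
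\end{proof}

\begin{proposition}\label{linear}
Let $\delta=s_0^2/1000$. Under \eqref{para}, for all $M\in2^\Z$,
\begin{gather}
\|w_M\|_\cE^2\le\|w_M(0)\|_{L^2}^2+C\ep\beta_M^2\jb M^\nu,\label{en}\\
\|w_M\|_X\les\jb M^{\gamma-\delta}\bigl(\|w_M\|_\cE+\ep\beta_M\bigr).\label{Xb}
\end{gather}
\end{proposition}

\begin{proof}
For $M\les1$, \eqref{Str} gives $\|\partial_xP_M(z_{\ll M}w)\|_{L^2}\les\ep\beta_M$, and both bounds follow. Let $M\gg1$. Then \eqref{en} is Lemma \ref{comm} with $m=1$ and $a=1_{[0,t]}$.

In \eqref{Xb}, the modulations $L\le M^{2\gamma-2\delta}$ are controlled by $\|w_M\|_\cE$. For larger $L$ we use \eqref{lin}. We test against $\varphi$ of frequency $\sim M$, modulation $\sim L$ and norm $1$ in $L^2$, so that $\|\varphi\|_\cE+\|\varphi\|_X\les L^{1/2}$. The term $F_M$ contributes $\ep\beta_MM^\nu$, which is acceptable. It remains to sum
\[
A_N=ML^{-1/2}\Bigl|\int\varphi\,z_N\tilde w\Bigr|
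\]
over $N\ll M$. Let $K=M^{s_0/100}$.

\medskip\noindent$\bullet$ \emph{The case $N>K$.} By \eqref{T2}, $A_N\lea N^{\gamma-s_0-\frac12}M^\gamma\ep\beta_M\le K^{-s_0/4}M^\gamma\ep\beta_M$.

\medskip\noindent$\bullet$ \emph{The case $N\le M^{-1/2}$.} We use the smaller of the two values of $\Gamma$ in Lemma \ref{tri}. This gives $A_N\les(MN/L)^{1/2}\log^2(ML/N)M^\gamma\ep\beta_M$. The sum over $N$ is $\lea M^{\frac14+\delta}\ep\beta_M$.

\medskip\noindent$\bullet$ \emph{The case $M^{-1/2}<N\le K$.} Here $\|z_N\|_X\les\ep K$. Suppose first that $\varphi$ or $z_N$ has modulation $\ge c_0NM^2$. We bound that factor in $L^2$, the other one in $L^2_tL^\infty$ by \eqref{Str}, and $\tilde w$ in $\cE$. The contribution is $\lea N^{-1/2}K\ep\beta_M\le M^{1/4}K\ep\beta_M$.

Suppose now that both modulations are $<c_0NM^2$. We split $z_N=\sum z_{N,k_1}$ according to intervals of $k$ of length $c_0M$, centered at points $k_1$. We split $\tilde w$ by a smooth partition of unity in $k$ at the same scale. A pair of pieces is called transversal if, for a dyadic piece $w_{M'}$ of $\tilde w$, the distance between the centers is between $M'/8$ and $8M'$.

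For the other pairs, \eqref{res} gives $|\Omega|\gtrsim NM^2$. Only modulations $\gtrsim NM^2$ of $\tilde w$ then contribute, and $\Gamma\les M^{-3/2}$ in Lemma \ref{tri}. Their total contribution is $\lea M^{\gamma-\frac12}K\ep\beta_M$.

The products of transversal pairs have $k=k_1+O(M)$, so they are almost orthogonal. We write each modulation piece of $z_{N,k_1}$ as a superposition of modulated free waves $V$. Bernstein's inequality in $x$ gives $\|Vf\|_{L^2}^2\les N\iint\rho_V\rho_f$. By Lemma \ref{mor} these pairs contribute
\[
\lea ML^{-1/2}N^{1/2}\|z_N\|_XM^{-1/2}(1+M^{\nu/2})\beta_M\les K^2M^{\frac14+\delta}\ep\beta_M .
\]
All these bounds are $\les M^{\gamma-\delta}\ep\beta_M$, because $\gamma\ge\frac14+\frac14s_0$.
\end{proof}

\begin{proposition}\label{apriori}
There is $\ep_0>0$ with the following property. Let $u$ solve \eqref{eq} on $[0,T]$, $T\le1$, with $\ep=\|u\|_{L^\infty_TH^{s_0,0}}\le\ep_0$. Then $\|u\|_{Z^{s_0}}\les\ep$ for $\gamma=\gamma_0$. Suppose moreover that $u\in L^\infty_TH^{\infty,0}$ and $\sigma\ge s_0$, and let $\ep_0$ also depend on $\sigma$. Then, for $R\ge1$,
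\begin{equation}\label{ap}
\|u\|_{L^\infty_TH^{\sigma,0}}\les\|\phi\|_{H^{\sigma,0}},\qquad\|P_{\ge R}u\|_{L^\infty_TH^{\sigma,0}}\les\|P_{\gtrsim R}\phi\|_{H^{\sigma,0}}+R^{-s_0/8}\|\phi\|_{H^{\sigma,0}}.
\end{equation}
\end{proposition}

\begin{proof}
We take $w=u$, $z=2u$, $F_M=-\partial_xP_M(u_{\gtrsim M}^2)$ and $\beta_M=C\jb M^{-\sigma}\|u\|_{Z^\sigma}$. Assume that $\|u\|_{Z^{s_0}}\les\ep$. For $M\les1$, \eqref{para} follows from \eqref{Str}. For $M\gg1$ it follows from \eqref{T2}, since
\[
\sum_{M'\gtrsim M}M(MM'^2)^{-1/2}M'^{\,2\gamma-s_0-\sigma}\log^3M'\les M^{\nu-\sigma}.
\]
By Proposition \ref{reg}, the assumption holds for $\gamma=\gamma_1$. Taking $\sigma=s_0$, \eqref{Xb} lowers $\gamma$ by $\delta$. After finitely many steps we reach $\gamma_0$.

If $u\in L^\infty_TH^{\infty,0}$, then $\|u\|_{Z^\sigma}<\infty$ as in \eqref{triv}. So \eqref{Xb} gives $\|u\|_{Z^\sigma}\les\|u\|_{L^\infty_TH^{\sigma,0}}$. We multiply \eqref{en} by $M^{2\sigma}$ and sum over $M\ge1$ or over $M\ge R$, recalling that $\nu=-3s_0/8$. For the low frequencies, the Duhamel formula gives $\|u_{\le1}\|_\cE\les\|\phi\|_{L^2}+\ep\|u\|_\cE$. This proves \eqref{ap}.
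\end{proof}

\section{Estimates on the difference and unconditional local well-posedness}\label{S6}

We set $\|\phi\|_B=\sup_{N\in2^\Z}N^{-1/2}\|\phi_N\|_{L^2}$.

\begin{proposition}\label{diff}
Let $u_1,u_2$ solve \eqref{eq} on $[0,T]$, $T\le1$, with small norms in $L^\infty_TH^{s_0,0}$. Then $w=u_1-u_2$ satisfies $\|w\|_{L^\infty_TB}\les\|w(0)\|_B$.
\end{proposition}

\begin{proof}
Let $\gamma=\gamma_0$, $z=u_1+u_2$ and $F_M=-\partial_xP_M(z_{\gtrsim M}w)$. By Proposition \ref{apriori}, $\ep=\|z\|_{Z^{s_0}}$ is small. Assume $\|w(0)\|_B<\infty$ and set $\beta=\sup_MM^{-1/2}\|w_M\|_{Z_M}$. This number is finite: for $M\ge1$ use Proposition \ref{apriori}, and for $M\le1$ note that the Duhamel term is $O(M)$ in $Z_M$.

We check \eqref{para} with $\beta_M=\beta M^{1/2}$, using \eqref{T2} and omitting the factor $\ep\beta\|g\|_{Z_M}$. The terms $z_{\sim M}w_N$ with $N\les M$ give
\[
\sum_{N\les M}\frac{MN^{1/2}\log^3(2+NM^2)}{\jb{NM^2}^{1/2}}\jb M^{2\gamma-s_0}\les M^{1/2}\jb M^\nu .
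\]
The terms $z_{M'}w_{\sim M'}$ with $M'\gg M$ give
\[
\sum_{M'\gg M}\frac{MM'^{1/2}\log^3(2+MM'^2)}{\jb{MM'^2}^{1/2}}\jb{M'}^{2\gamma-s_0}\les M^{1/2}\jb M^\nu,
\]
because $2\gamma-s_0-\frac12=-s_0/2$. Proposition \ref{linear} now yields
\[
\|w\|_{L^\infty_TB}^2\les\|w(0)\|_B^2+\ep\beta^2,\qquad\beta\les\|w\|_{L^\infty_TB}+\ep\beta,
\]
and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
We choose $s_0\le s$. Two solutions in $L^\infty_TH^{s,0}$ become small after a dilation. If they have the same datum, Proposition \ref{diff} on successive time intervals shows that they coincide.

For the existence, we may assume by dilation that $\phi$ is small, and we work on $[0,1]$. By \cite[Theorem 1.1 and Section 7]{GM}, the datum $P_{\le n}\phi$ gives a solution $u^n\in C_tH^{\infty,0}$, which exists as long as its $H^{1,0}$ norm is bounded. We apply \eqref{ap} with $\sigma=s_0$, $s$ and $1$. A continuity argument shows that $u^n$ exists on $[0,1]$ and stays small in $H^{s_0,0}$.

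By Proposition \ref{diff}, $(u^n)$ is a Cauchy sequence in $L^\infty_tB$. By \eqref{ap}, its high frequencies are uniformly small in $H^{s,0}$. So it converges in $C([0,1];H^{s,0})$ to a solution. This convergence is uniform when $\phi$ varies in a compact set. For fixed $n$, the map $\phi\mapsto u^n$ is continuous by the result of \cite{GM} at high regularity. The continuity of $\phi\mapsto u$ follows.
\end{proof}

\section{Non uniqueness at the threshold}\label{S7}

The auxiliary notation of Sections \ref{S3}--\ref{S6} is no longer in force. We write $z=(t,x,y)$, with $t\le1$, and
\[
\cD=\partial_x\cL=\partial_t\partial_x+\tfrac14\partial_x^4-\tfrac34\partial_y^2 .
\]

\subsection{The iteration}
We look for $u$ as the limit of $u^j=v^j+w^j$, where $w^j=\partial_x^2\Psi^j$ and
\begin{equation}\label{veq}
\cL v^j+\partial_x\bigl((v^j)^2+E^j\bigr)=0,\qquad v^j=0\text{ for }t\le0 .
\end{equation}
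The functions $\Psi^j$ and $E^j$ are real and smooth. They are supported in the closed ball $\mathcal O$ of center $z_0=(\frac12,0,0)$ and radius $\frac14$. Then
\begin{equation}\label{defect}
\cD u^j+\partial_x^2\bigl((u^j)^2+D^j\bigr)=0,\qquad D^j:=E^j-\cD\Psi^j-(w^j)^2-2v^jw^j ,
\end{equation}
and we want the defect $D^j$ to tend to $0$ in $L^\infty_tL^1$.

The constants are chosen in the following order: a small $\epsilon>0$ and $n_0=\lceil1/\epsilon\rceil$, then $C_*$, $C_1$, $K$, and finally $\lambda_0$, all large. Implicit constants do not depend on $K$, $\lambda_0$ or $j$. Let $\kappa=\kappa_*$, $b=\frac{1+\kappa}{2\kappa}$ and $\rho=\frac12(1-2\kappa-\kappa^2)$, so that $\rho=2bs_*$. We set
\[
\lambda_j=\lambda_0^{b^j},\qquad N_j=2^{-j}\lambda_j,\qquad\ell_j=2^j\lambda_j^{-\kappa},\qquad r_j=K2^{-j}\lambda_j^{-\rho}.
\]
For a given $j$ we write $N,\ell,r$ for $N_j,\ell_j,r_j$, and $M,\ell',r'$ for the values at $j+1$. We also set $N_-=N_{j-1}$, $Y=\ell/N$ and $A=(Mr/(\ell\ell'))^{1/2}$. One checks that
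\begin{equation}\label{id}
\ell'^2=4Y,\qquad\frac1{AY}=4K^{-1/2}\frac{r'}r,\qquad M^{s_*}r^{1/2}\le K^{1/2}2^{-j/2}.
\end{equation}
Up to $10^{-4}$, the parameters are the following powers of $N$:
\[
\begin{array}{c|cccccccc}
&M&N_-&\ell&Y&\ell'&r&r'&A\\\hline
\log_N&3.0325&0.3298&-0.1974&-1.1974&-0.5987&-0.2831&-0.8585&1.7728
\end{array}
\]
Here $\lea$ allows a factor $N^{C\epsilon}$ with $C$ absolute. ``Negligible'' means $O(N^{-100})$ in all the norms used.

A cell of level $j$ is a box of a lattice with sides $(\ell N^{-2},\ell,Y)$. We use the phase $\Phi=N^3t+Nx+N^2y$ and the scaled gradients
\[
Z=(\ell N^{-2}\partial_t,N_-^{-1}\partial_x,Y\partial_y),\quad\tilde Z=(\ell N^{-2}\partial_t,\ell\partial_x,Y\partial_y),\quad\nabla_N=(N^{-3}\partial_t,N^{-1}\partial_x,N^{-2}\partial_y).
\]
Primes refer to level $j+1$.

We start from $\Psi^0=0$ and $E^0=G_0:=r_0\exp\bigl(-(1-16|z-z_0|^2)^{-1}\bigr)1_{\mathcal O}$. The induction hypothesis is that
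\[
D^j=D_0+\re(D_1e^{i\Phi})+R,
\]
with smooth functions supported in $\mathcal O$ that satisfy the following.
\begin{itemize}
\item[(A1)] $D_0\ge0$ and $\|D_0\|_{L^\infty_tL^1}\le r$. Where $D_0<N^{0.9}$ we have $D_1=0$. Where $D_0<N^{-1}$ we have $D_0=G_0$ and $R=w^j=0$.
\item[(A2)] At any point where $D_0\ge N^{-5}$, the function $D_0$ varies by a factor at most $C_*$ within ten cells. Moreover, for $|\alpha|\le n_0$,
\begin{gather*}
|Z^\alpha D_0|\le C_*D_0,\qquad|Z^\alpha D_1|\le K^{-1/8}D_0,\qquad|\nabla_N^\alpha R|\le N^{-1}D_0,\\
|\nabla_N^\alpha w^j|\le\min(N^{0.6},N^{0.01}D_0/r).
\end{gather*}
\item[(A3)] At each previous step, with the parameters of that step, the increments $E=E^{j+1}-E^j$ and $\delta v=v^{j+1}-v^j$ satisfy
\begin{align}
\|\tilde Z'^\alpha E\|_\cE&\le C_\alpha N^{1.64}&&\text{for all }\alpha,\label{Eb}\\
\|\tilde Z'^\alpha\delta v\|_\cE+\|\tilde Z'^\alpha\delta v\|_{L^\infty}&\le N^{-0.89}&&\text{for }|\alpha|\le n_0 .\label{vb}
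\end{align}
\end{itemize}
This holds for $j=0$, because $|\partial^\alpha G_0|\les G_0\log^{2|\alpha|}(r_0/G_0)$. The solution $v^0$ is smooth and of size $O(r_0)$, by the energy method recalled in Proposition \ref{incr}.

\subsection{The wave packets}
Let $\sum_Q\chi_Q^2=1$ be a smooth partition of unity, where $\chi_Q$ is supported within one cell of the lattice point $z_Q$. Let $\tilde\chi_Q$ be a cutoff that equals $1$ on the support of $\chi_Q$ and is supported within two cells of $z_Q$. We choose it flat at the boundary of its support, so that $|\tilde Z^\alpha\tilde\chi_Q|\les\tilde\chi_Q^{1-\epsilon}$. Set
\[
c_Q=D_0(z_Q),\qquad\epsilon_1=\frac{r'}{C_1r},\qquad\theta_Q^2=\Bigl(1-\epsilon_1\Bigl(1+\frac r{c_Q}\Bigr)\Bigr)_+,\qquad\varkappa=\sum_Q(1-\theta_Q^2)\chi_Q^2 ,
\]
with $\theta_Q=0$ if $c_Q=0$. We will cancel $(1-\varkappa)D^j$ and keep $\varkappa D^j$. By (A2),
\begin{equation}\label{keep}
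\varkappa D_0\sim\min\bigl(D_0,\epsilon_1(D_0+r)\bigr),\qquad|\tilde Z^\alpha\varkappa|\les\varkappa .
\end{equation}
From now on we only consider the $Q$ with $\theta_Q>0$. For these, $c_Q\gtrsim r'$ and $\tilde\chi_Q$ is supported in $\mathcal O$.

We mollify $D_0$ and $D_1$ at $N^{-\epsilon}$ times the scales of $Z$, with a compactly supported kernel whose moments of orders $1$ to $n_0$ vanish. Let $D^\flat=D_0^\flat+\re(D_1^\flat e^{i\Phi})$ be the result. Near $Q$, the $Z$-derivatives of $D_0^\flat$ and $D_1^\flat$ are $O(c_Q)$ up to order $n_0$. They are $O_\alpha(N^{\epsilon|\alpha|}c_Q)$ at any order $\alpha$.

We say that $f$ has \emph{size} $S$ if $|Z'^\alpha f|\les S$ for $|\alpha|\le n_0$. Each component of $Z'$ is at most $N^{-0.6}$ times the one of $Z$, and at most the one of $\nabla_N$. In particular $D^j-D^\flat$ has size $N^{-0.6}c_Q$ near $Q$.

With $\alpha_Q^2=c_Q/(8C_*)$, we attach to $Q$ two indices $\iota=(Q,1),(Q,2)$ and two profiles
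\[
\psi_{Q,1}=\theta_Q\chi_Q\Bigl(\alpha_Qe^{-i\Phi}+\frac{D_1^\flat}{2\alpha_Q}\Bigr),\qquad\psi_{Q,2}=\theta_Q\chi_Q\Bigl(D_0^\flat-\alpha_Q^2-\frac{|D_1^\flat|^2}{4\alpha_Q^2}\Bigr)^{1/2}.
\]
The quantity under the root is $\sim c_Q$. We have
\[
\sum_\iota|\psi_\iota|^2=(1-\varkappa)D^\flat,\qquad|\psi_\iota|^2=m_\iota+\re h_\iota,
\]
where $m_\iota$ does not contain $e^{\pm i\Phi}$, $h_{Q,1}=\theta_Q^2\chi_Q^2D_1^\flat e^{i\Phi}$ and $h_{Q,2}=0$. The phase $e^{-i\Phi}$ solves $i\psi_y+\psi_{xx}=0$, and $N/\ell+N_-^2\les1/Y$. Hence
\begin{equation}\label{schr}
(i\partial_y+\partial_x^2)\psi_\iota\quad\text{has size}\quad c_Q^{1/2}/Y .
\end{equation}

The profiles are switched on one at a time. In each time layer of cells, $\sum_Q(c_Q+r)\ell Y\les r$. So there are powers of two
\[
n_\iota\sim\frac r{(c_Q+r)\ell Y}
\]
with $\sum_\iota1/n_\iota\le1/8$ in each layer. By Kraft's elementary lemma, we can choose residue classes $\mathcal J_\iota\subset\Z$ modulo $n_\iota$ that are disjoint within a layer, and congruent modulo $8$ to the number of that layer. Let $t_1=100Y/M$ and
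\[
x_1=x+2My+3M^2t,\qquad x_{Q,\nu}=x_Q+2My_Q+3M^2\nu t_1 .
\]
Fix a real $a\in C_0^\infty(-1,1)$ with $\int a^2=1$, and set
\[
a_\iota(x_1)=\gamma_\iota\sum_{\nu\in\mathcal J_\iota}a\Bigl(\frac{x_1-x_{Q,\nu}}{\ell'}\Bigr),\qquad\gamma_\iota^2=\frac{3M^2t_1n_\iota}{\ell'}\sim\frac{A^2}{c_Q+r},\qquad\cA=\sum_\iota a_\iota\psi_\iota .
\]
The function $F_\iota=a_\iota^2-1$ is periodic with mean zero.

We call \emph{packet} the set $\operatorname{supp}\chi_Q\cap\{|x_1-x_{Q,\nu}|\le\ell'\}$, for $\nu\in\mathcal J_\iota$. It lies in $\{|t-\nu t_1|\le t_1/3\}$. At any time there is thus at most one packet, and its area is $\les\ell\ell'/M=r/A^2$. The function $\cA$ has size $A$, and
\begin{equation}\label{A2}
|\cA|^2=(1-\varkappa)D^\flat+\sum_\iota(m_\iota+\re h_\iota)F_\iota .
\end{equation}

The error of the packets will be dominated by
\[
G=H\sum_\iota\tilde\chi_Q\sum_{\nu\in\mathcal J_\iota}\Bigl\langle\frac{x_1-x_{Q,\nu}}{\ell'}\Bigr\rangle^{-2},\qquad H=K^{1/4}\frac AY .
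\]
Let $\bar G=\pi H\sum_\iota\gamma_\iota^{-2}\tilde\chi_Q$ be its mean in $x_1$. We have $G\gtrsim H$ on the packets. By \eqref{id} and \eqref{keep},
\begin{equation}\label{G}
\|G\|_{L^\infty_tL^1}\les Hr/A^2\les K^{-1/4}r',\qquad\bar G\ \text{ has size }\ K^{-1/4}\varkappa D_0 .
\end{equation}
The increment of the forcing term is
\[
E=\sum_\iota m_\iota F_\iota+G-\bar G .
\]
It satisfies $\|E\|_{L^\infty_tL^1}\les r$. It also satisfies \eqref{Eb}, since $Ar^{1/2}\le N^{1.64}$.

The function $E$ is a sum of products of a slowly varying function by a periodic function of $x_1$ with mean zero. The periods in time are $t_1n_\iota\les1/\Lambda$, where $\Lambda=M\ell\gg N^{2+2\epsilon}/\ell$. Let $\mathsf h=N^{2\epsilon}/Y$. Up to a negligible term, the space-time spectrum of $E$ lies in the set
\begin{equation}\label{spec}
|\tau|\gtrsim\Lambda,\qquad|\tau-\tfrac32M\eta|\les M\mathsf h,\qquad\Bigl|\xi-\frac\eta{2M}\Bigr|\les N^{2\epsilon}N_-,\qquad|\xi|\le\frac{N^\epsilon}{\ell'} .
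\end{equation}

\subsection{The radiation}

\begin{lemma}\label{rad}
The function $V=-\int_0^tU(t-t')\partial_xE(t')dt'$ splits as $V_1+V_2$, where
\begin{gather*}
\|V_1\|_{L^\infty_tH^{1,0}}\le N^{-1.59},\qquad\|V_1\|_{L^\infty}\le N^{-1.2},\qquad\|\partial_xV_1\|_{L^\infty}\le1,\\
\|V_2\|_{L^\infty}+\|\partial_xV_2\|_{L^\infty}\le N^{-1.51},\qquad\|V_2(t)\|_{L^2(|y|\le y_0)}\le N^{-0.9}\min(1,y_0/M)^{1/2}\quad(y_0\ge1).
\end{gather*}
\end{lemma}

\begin{proof}
We split the spatial frequencies into three regions. We use two simple facts. First, $|\hat E(t,\zeta)|\les r$. Second, if $|\tau-\omega|\ge d$ on the spectrum of $F$, then its Duhamel integral is $O(d^{-1}\|F\|_\cE)$ in $\cE$. Let $\mathsf h_1=N^\epsilon\mathsf h$ and $\mathsf h_2=N^{3\epsilon}\mathsf h$. The first two regions and the negligible terms form $V_1$.

\medskip\noindent$\bullet$ \emph{The region $|\eta|\les\mathsf h_2$.} Here $|\xi|\lea N_-$. So this part $E^{lo}$ of $E$ satisfies $\|E^{lo}\|_\cE\lea r(N_-/Y)^{1/2}\le N^{0.481}$.

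The frequencies with $|\omega|\ll\Lambda$ contribute $\lea N_-\Lambda^{-1}N^{0.481}\le N^{-2.02}$ in $\cE$.

If $|\omega|\gtrsim\Lambda$, then $|\xi|k^2\gtrsim\Lambda$. It follows that $|\partial_\xi\omega|\sim k^2$, $|\xi|\lea Y^{-2}\Lambda^{-1}$ and $|\xi/k|\lea Y^{-3}\Lambda^{-2}$. For fixed $\eta$ we change variables from $\xi$ to $\omega$ and use Plancherel's theorem. This bounds the contribution in $\cE$ by $\sup|\xi/k|\,\|E^{lo}\|_{L^1_xL^2_{ty}}$. As $E^{lo}$ is supported in $|x|\le1$, this is $\le N^{-1.595}$.

In both cases the other bounds follow from Bernstein's inequality.

\medskip\noindent$\bullet$ \emph{The region $|\eta|\gtrsim\mathsf h_2$, $|\eta-2M\xi|\gtrsim\mathsf h_1$.} We localize $|\eta|$ and $|\eta-2M\xi|$ dyadically. Let $\mu_-\le\mu_+\lea M/\ell'$ be the two sizes. Then $|\xi|\les\mu_+/M$, and the piece has area $\les\mu_+\mu_-/M$. By \eqref{spec},
\[
|\tau-\omega|=\Bigl|\frac{3\eta}{4\xi}(2M\xi-\eta)+O(M\mathsf h)\Bigr|\gtrsim M\mu_- .
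\]
The contribution is $\les r\mu_+^{3/2}M^{-5/2}\mu_-^{-1/2}\le N^{-3}$ in $\cE$. It is $\les r\mu_+^2M^{-3}\le N^{-2.1}$ in $L^\infty$.

\medskip\noindent$\bullet$ \emph{The region $|\eta|\gtrsim\mathsf h_2$, $|\eta-2M\xi|\les\mathsf h_1$.} This is $V_2$. We localize smoothly to $|\xi|\sim\lambda$, with $\mathsf h_2/M\les\lambda\les N^\epsilon/\ell'$, so that $\lambda^2\les\mathsf h_1$. Let $\mathcal K$ be the corresponding kernel of $U(t)$, and let $\Theta=1+t\mathsf h_1^2/\lambda$. By \eqref{disp},
\[
|\mathcal K|\les\min(\lambda\mathsf h_1,1/t)\les\mathsf h_1^2/(\lambda\Theta).
\]
With $\eta'=\eta-2M\xi$, the phase is $\xi x_1+\eta'(y+3Mt)+t\,\omega(\xi,\eta')$. By integration by parts, $\mathcal K$ is negligible unless $|x_1|\le N^\epsilon\Theta/\lambda$ and $|y+3Mt|\le N^\epsilon\Theta/\mathsf h_1$. These conditions imply
\begin{equation}\label{ray}
|x-3M^2t|\lea M\Theta/\mathsf h_1,\qquad|y|\ge Mt-1 .
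\end{equation}
Recall that $E$ is supported in $|x|,|y|\le1$. For a given point of observation and a given dyadic size of $\Theta$, the times that contribute form a set of measure $\lea\Theta/(M\mathsf h_1)$. Hence the piece is bounded in $L^\infty$ by
\[
\lea\lambda\,r\cdot\frac{\mathsf h_1^2}{\lambda\Theta}\cdot\frac\Theta{M\mathsf h_1}\lea\frac r{MY}\le N^{-2.118},
\]
and its $x$-derivative by $N^{-1.51}$.

The same bounds hold for the solution $V_I$ generated by $1_IE$, for any interval $I$. The energy identity then gives
\[
\|V_I\|_\cE^2\lea|I|\cdot\frac r{\ell'MY}\cdot r\le|I|N^{-1.802}.
\]
By \eqref{ray}, only $I=[t-Cy_0/M,t]\cap[0,1]$ matters in the region $|y|\le y_0$.
\end{proof}

\begin{proposition}\label{incr}
The solution $v^{j+1}$ of \eqref{veq} with $E^{j+1}=E^j+E$ exists for $t\le1$, and \eqref{vb} holds.
\end{proposition}

\begin{proof}
By (A3),
\[
\|v^j\|_{L^\infty_tH^{1,0}}+\|v^j\|_{L^\infty}+\ell'^{-1}\|\tilde Z'v^j\|_{L^\infty}\les1,\qquad\|\nabla_{x,y}E^j\|_\cE\les N^{1.74}.
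\]
The function $f=\partial_x^{-1}v^j_y$ solves $\cL f+2v^jf_x=-E^j_y$, so $\|f\|_\cE\les N^{1.74}$. Since $\frac d{dt}\|yv^j\|_{L^2}\les\|f\|_{L^2}+\|E^j_x\|_{L^2}$, we obtain
\begin{equation}\label{mom}
\|\jb y^{1/2}v^j\|_\cE\les N^{0.87}.
\end{equation}

By the classical energy method (see \cite{IN}), $v=v^{j+1}$ exists in $H^\infty(\R^2)$ as long as $\nabla_{x,y}v$ is bounded. Its time derivatives solve linearized equations with zero data, and they belong to $H^\infty$ as well. We argue by continuity, under the assumption that $\|\tilde Z'\delta v\|_{L^\infty}\le N^{-0.8}$ up to the current time.

Let $\|v\|_{n,t}^2=\sum_{|\alpha|\le n}\|\tilde Z'^\alpha v\|^2_{L^2((-\infty,t)\times\R^2)}$. Moser's commutator estimate in the half-space gives
\[
\|[\tilde Z'^\alpha,v]\partial_xv\|_{0,t}\les_n\ell'^{-1}\|\tilde Z'v\|_{L^\infty}\|v\|_{n,t}\les_n\|v\|_{n,t}\qquad(|\alpha|\le n).
\]
The energy estimate, \eqref{Eb} and Gronwall's lemma then yield
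\begin{equation}\label{high}
\|\tilde Z'^\alpha v\|_\cE\le C_\alpha N^3\qquad\text{for all }\alpha .
\end{equation}
The same holds for $v^j$ and for $V$.

The function $g=\delta v-V$ solves
\[
\cL g+\partial_x\bigl(2(v^j+V)g+g^2+S\bigr)=0,\qquad S=2v^jV+V^2 .
\]
By Lemma \ref{rad}, $\|\partial_xS\|_\cE\les N^{-1.51}$, and $\partial_x(v^j+V)$ is bounded. The $L^2$ energy estimate gives $\|g\|_\cE\les N^{-1.51}$.

We decompose dyadically in $\jb y$ and use \eqref{mom}. This gives
\[
\|v^jV_2\|_{L^\infty_tL^1}\lea N^{-0.9}M^{-1/2}N^{0.87}\le N^{-1.54}.
\]
It follows that $2(v^j+V)g+g^2+S$ is $O(N^{-1.51})$ in $L^\infty_tL^1$. By \eqref{high}, the frequencies $|\xi|>N^\epsilon/\ell'$ of $g$ are negligible. For the other frequencies, the Duhamel formula and \eqref{disp} give $\|g\|_{L^\infty}\lea\ell'^{-1}N^{-1.51}\le N^{-0.91}$.

Altogether, $\|\delta v\|_\cE+\|\delta v\|_{L^\infty}\les N^{-0.9}$. Interpolating with \eqref{high} at a high order, we obtain \eqref{vb}. This closes the continuity argument.
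\end{proof}

\subsection{The new defect}
We set $\Psi^{j+1}=\Psi^j+\Psi_1+\Psi_2+\Psi_3$, where the $\Psi_i$ are defined below, and $W_i=\partial_x^2\Psi_i$.

\medskip\noindent$\bullet$ \emph{The main term.} Let $\Psi_1=-\sqrt2M^{-2}\re(\cA e^{i\Phi'})$. Then $W_1=\sqrt2\re(\tilde\cA e^{i\Phi'})$, where $\tilde\cA-\cA$ has size $AN/M$. We have
\[
e^{-i\Phi'}\cD e^{i\Phi'}=iM\partial_t-\tfrac32M^2(i\partial_y+\partial_x^2)+iM\partial_x^3+\cD,
\]
and, for $B=B(x_1)$,
\begin{equation}\label{prod}
(\partial_t\partial_x-\tfrac34\partial_y^2)(Bh)=B'(3M^2h_x-3Mh_y+h_t)+B(h_{tx}-\tfrac34h_{yy}).
\end{equation}
When we apply these formulas to $a_\iota\psi_\iota$, the terms $M^3a_\iota'\psi_\iota$ cancel, and so do the terms $M^2a_\iota'\partial_x\psi_\iota$. What remains is
\[
-\tfrac32M^2\bigl(a_\iota(i\partial_y+\partial_x^2)\psi_\iota+a_\iota''\psi_\iota\bigr),
\]
plus terms of size $MN^3A\ll M^2A/Y$. By \eqref{schr} and $\ell'^2=4Y$, $\cD\Psi_1$ is the real part of $e^{i\Phi'}$ times a function of size $A/Y$.

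\medskip\noindent$\bullet$ \emph{The second harmonic.} We have $e^{-2i\Phi'}\cD e^{2i\Phi'}=3M^4(1+\mathcal T)$. The differential operator $\mathcal T$ reduces the size of $\tilde\cA^2$, and of its derivatives, by a factor $N/M$. Let
\[
\Psi_2=-(3M^4)^{-1}\re\bigl(e^{2i\Phi'}(1-\mathcal T)\tilde\cA^2\bigr).
\]
Then $W_2$ and $\cD\Psi_2+\re(\tilde\cA^2e^{2i\Phi'})$ are the real parts of $e^{2i\Phi'}$ times functions of sizes $A^2/M^2$ and $A^2N^2/M^2$ respectively.

\medskip\noindent$\bullet$ \emph{The terms $h_\iota F_\iota$.} By (A1), they occur only where $c_Q\gtrsim N^{0.9}$. Let $B_\iota$ be the primitive of $F_\iota$ with mean zero, and let
\[
\Psi_3=-\sum_\iota\re\frac{h_\iota B_\iota}{3iM^2N}.
\]
Let $1_{pk}$ be the indicator function of the packets. Near $Q$, the function $c_QF_\iota$ has size $c_Q+A^21_{pk}$. The function $c_QB_\iota$ has size $c_QM^2t_1n_\iota\les Mr/\ell$, and $\partial_xh_\iota-iNh_\iota$ has size $N_-c_Q$. By \eqref{prod},
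\[
\cD\Psi_3+\sum_\iota F_\iota\re h_\iota\quad\text{has size}\quad\frac{N_-}N(c_Q+A^21_{pk})+\frac{N^3r}{M\ell}\le N^{-0.05}(\epsilon_1c_Q+H1_{pk}).
\]
Moreover $W_3$ has size $Nr/(M\ell)+A^2/M^2\le N^{-2}$.

\medskip
Let $\tilde u=w^j+v^{j+1}$, which has size $N^{0.6}$. By \eqref{defect} and \eqref{A2}, $D^{j+1}=D_0'+\re(D_1'e^{i\Phi'})+R'$, where
\begin{align*}
\re(D_1'e^{i\Phi'})&=-\cD\Psi_1-2W_1(\tilde u+W_3),\\
R'&=-\cD\Psi_2-\re(\tilde\cA^2e^{2i\Phi'})-W_2(W_2+2W_1+2W_3+2\tilde u),\\
D_0'&=G+\varkappa D^j+(1-\varkappa)(D^j-D^\flat)-\bar G+|\cA|^2-|\tilde\cA|^2\\
&\qquad-\Bigl(\cD\Psi_3+\sum_\iota F_\iota\re h_\iota\Bigr)-W_3(W_3+2\tilde u)-2\,\delta v\,w^j .
\end{align*}
The functions $D_1'$ and $R'$ are supported on the packets. The first has size $A/Y=K^{-1/4}H$. The second satisfies
\[
|\nabla_M^\alpha R'|\les(A^2N^2+A^3)/M^2\ll M^{-1}H .
\]

We turn to $D_0'$. Recall that $\varkappa\gtrsim\epsilon_1\ge N^{-0.58}$. The term $\delta v\,w^j$ has size $N^{-0.88}D_0/r\ll\epsilon_1D_0$, by (A2) and \eqref{vb}. The term $|\cA|^2-|\tilde\cA|^2$ has size $A^2N/M\ll H$ and is supported on the packets. The term $W_3(W_3+2\tilde u)$ has size $N^{-1}$ and is supported where $\varkappa D_0\ge1$. Together with (A2), \eqref{G} and the bounds above, this shows that
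\begin{equation}\label{new}
D_0'-(G+\varkappa D_0)\quad\text{has size}\quad K^{-1/8}(G+\varkappa D_0).
\end{equation}

We can now verify the induction hypothesis at level $j+1$. By \eqref{keep}, \eqref{G} and \eqref{new},
\[
\|D_0'\|_{L^\infty_tL^1}\les K^{-1/4}r'+\epsilon_1r,
\]
which is $\le r'$ when $C_1$ and then $K$ are large. On the packets we have $D_0'\gtrsim H\gg M^{0.9}$, and on the supports of the $\tilde\chi_Q$ we have $D_0'\gtrsim r'\gg M^{-1}$. Outside these supports, $\varkappa=1$ and $D_0'\sim D_0$. Hence $D_0'<M^{-1}$ forces $D_0<N^{-1}$, and then $D_0'=G_0$ and $R'=w^{j+1}=0$. This gives (A1).

Where $D_0<N^{-5}$, (A2) is a property of $G_0$. Elsewhere, each component of $\tilde Z'$ gains a power of $N$ when it falls on $\varkappa$, on $D_0$ or on $\tilde\chi_Q$. For $\tilde\chi_Q$ we use its flatness and the lower bound $\varkappa D_0\gtrsim r'$ on its support. The function $x_1$ varies by $O(\ell')$ on a cell of level $j+1$. Therefore $G+\varkappa D_0$ satisfies the two conditions on $D_0$ in (A2), with a constant that depends only on $n_0$. We take $C_*$ larger than this constant. By \eqref{new}, $D_0'$ then satisfies these conditions too.

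The bounds on $D_1'$ and $R'$ follow. Finally, we have $N^{0.01}D_0/r\les N^{0.01}D_0'/r'$. The derivatives $\nabla_M^\alpha W_1$ and $\nabla_M^\alpha W_2$ are $O(A)$, with $A\ll\min(M^{0.6},H)$, and $W_3$ has size $N^{-2}$. This gives the bound on $w^{j+1}$. The induction is complete.

\subsection{Proof of Theorem \ref{main}(2)}
For $i=0,1$ we have $\|\partial_x^i(W_1+W_2)\|_\cE\les M^ir^{1/2}$. By \eqref{id} and \eqref{vb},
\[
\|u^{j+1}-u^j\|_{L^\infty_tH^{s_*,0}}\les K^{1/2}2^{-j/2}+N_j^{-0.29}.
\]
So $u^j$ converges in $C([0,1];H^{s_*,0})$ to a function $u$ that vanishes for $t\le\frac14$. Since $\|D^j\|_{L^\infty_tL^1}\les r_j\to0$, \eqref{defect} shows that $u$ solves \eqref{eq}.

It remains to see that $u\ne0$. At each step $|\Psi_i|\le N^{-4}$. Together with \eqref{vb}, this gives $\langle u-v^0,\varphi\rangle=O(N_0^{-0.89})$ for any fixed test function $\varphi$. On the other hand, $v^0=r_0v_*+O(r_0^2)$, where $v_*\neq0$ is the solution of the linear equation with forcing term $-\partial_xG_0/r_0$. It does not depend on $\lambda_0$. Since $N_0^{-0.89}\ll r_0\ll1$, we conclude that $u\ne0$ for large $\lambda_0$. We finally move the origin of time to $\inf\{t:u(t)\ne0\}$. \qed

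\end{document}
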